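\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\n}{\noindent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ND}{ND}

\begin{document}

\title[Randomness and differentiability in every dimension]{Computable randomness and differentiability\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

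\begin{abstract}
We describe where computable Lipschitz functions of several variables can fail to be differentiable.

\n (1) A point $z\in\R^n$ is computably random if and only if every computable Lipschitz function $\R^n\to\R$ is differentiable at $z$. This answers a question of Brattka, Miller and Nies. One may use instead the functions that are nondecreasing in each variable, or second derivatives of convex functions with Lipschitz gradient.

\n (2) A set is the non-differentiability set of a computable Lipschitz map $\R^n\to\R^n$ if and only if it is $\Sigma^0_3$ and one computable martingale succeeds on all its points. The dimension of the target cannot be lowered.

\n (3) By relativization, the non-differentiability sets of Lipschitz maps $\R^n\to\R^n$ are exactly the null $G_{\delta\sigma}$ sets. This extends Zahorski's theorem to all dimensions.
\end{abstract}

\maketitle
\tableofcontents

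\section{Introduction}

The main theorem of Brattka, Miller and Nies \cite{BMN} identifies the computably random reals with the points at which all computable nondecreasing functions have a derivative. Their paper ends by asking whether, for $z$ in $n$-dimensional space,

\medskip
\n ($*$) \ $z$ is computably random $\ \Leftrightarrow$

\hfill every computable Lipschitz function is differentiable at $z$.
\medskip

\n We prove ($*$) for all $n$. We then pass from points to sets, and determine exactly which sets occur as non-differentiability sets. Before describing the results we recall what is known, in the effective and in the classical setting.

\subsection{Some background} \

\n\emph{Effective results.} For $n=1$, the equivalence ($*$) is due to Freer, Kjos-Hanssen, Nies and Stephan \cite{FKNS}. Galicki and Turetsky \cite{GT} proved the implication ``$\Rightarrow$'' for all $n$. They also showed that a computable function that is nondecreasing in each variable has partial derivatives at computably random points. Galicki \cite{Ga1,Ga2,Ga3} characterized computable randomness in $\R^n$ by differentiability of computable monotone maps $\R^n\to\R^n$, and by twice differentiability of computable convex functions. His counterexamples at non-random points come from optimal transport. They carry no Lipschitz bound on the map or on the gradient, so they do not give ``$\Leftarrow$'' in~($*$).\footnote{This implication is asserted without proof in \cite{Blog}. The later papers \cite{BMN,GT} treat it as open.}

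\smallskip
\n\emph{Classical results.} Zahorski \cite{Za} showed that the non-differentiability sets of Lipschitz functions on the line are the null $G_{\delta\sigma}$ sets; see also \cite{FP}. For $n\ge2$, Preiss \cite{Pr} found a null set that contains a point of differentiability of every real-valued Lipschitz function. Preiss and Speight \cite{PS} did the same for maps into $\R^{n-1}$. On the other hand, by work of Alberti, Cs\"ornyei and Preiss \cite{ACP}, each null set in the plane is \emph{contained} in the non-differentiability set of a Lipschitz map $\R^2\to\R^2$. The extension to $n\ge 3$ was announced by Cs\"ornyei and Jones (see the introduction of \cite{PS}). We know of no published proof, and we do not use it. The version for singular measures is a theorem of De~Philippis and Rindler \cite{DR}, building on Alberti and Marchese~\cite{AM}.

\subsection{Results on points} \

\n Theorem~\ref{thm:points} says that each of the following is equivalent to computable randomness of $z\in\R^n$.

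\smallskip
\n (a) All computable functions that are nondecreasing in each variable are differentiable at $z$. For $n=1$ this is the condition in \cite{BMN}.

\n (b) All computable Lipschitz functions are differentiable at $z$, or merely have partial derivatives at $z$.

\n (c) All computable convex functions with Lipschitz gradient are twice differentiable at $z$.

\smallskip
That (c) implies randomness strengthens both of Galicki's converse results, since the gradient of such a function is a computable map that is monotone and Lipschitz at the same time.

\subsection{Results on sets} \

\n Call a set \emph{computably null} if a single computable martingale succeeds on all its points. In Theorem~\ref{thm:sets} we show that

\medskip
\n ($**$) \ $E$ is the non-differentiability set of a computable Lipschitz

\hfill map $\R^n\to\R^n$ $\ \Leftrightarrow\ $ $E$ is $\Sigma^0_3$ and computably null.
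\medskip

\n The same sets arise from finite families of functions as in (a) or (c). To our knowledge, ($**$) is new even for $n=1$. It fails for maps into $\R^{n-1}$ (Proposition~\ref{prop:target}). Relative to an oracle it gives Zahorski's description in every dimension (Corollary~\ref{cor:zahorski}). In particular we obtain a proof of the converse of Rademacher's theorem announced by Cs\"ornyei and Jones, with equality of sets in place of containment.

\subsection{Discussion of the method} \

\n There are three steps in going from a martingale to a function.

\smallskip
\n\emph{From martingales to convex functions.} Optimal transport turns a martingale into a computable convex function $u$ that cannot be touched from above by a paraboloid at any point of success. The use of a computable Brenier potential is Galicki's idea \cite{Ga2,Ga3}. We then take the lower envelope of the paraboloids $|x|^2/2+(\text{affine})$ that lie above $u$, a regularization of Lasry--Lions type \cite{LL}. Its Hessian is between $0$ and $I$, and has trace at least $1$ near every point of success.

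The closest earlier work for this step is G\'asp\'ar's recent solution of Laczkovich's problem \cite{Gas}. He covers null sets by thin ``generalized strips'', defined through proximal maps of convex functions. In the classical setting this yields essentially the same kind of Hessian. His proof goes through Brouwer's fixed point theorem, and his paper does not consider computability or non-differentiability sets.

\smallskip
\n\emph{Removing unwanted singularities.} For ($**$) we need a version of this envelope that is twice differentiable everywhere. We obtain it by averaging over a nested family of open sets, much as one does on the line in proofs of Zahorski's theorem. The series that prepares the averaging is modelled on the $A_1$ weights of Coifman and Rochberg~\cite{CR}.

\smallskip
\n\emph{Iteration.} We add such functions at finer and finer scales. Their Hessians are not under our control. We therefore multiply each one by a coefficient that depends on the current derivative, so that the derivative stays bounded but cannot converge. For (c), the coefficient is a normal vector, as in Nash's $C^1$ embedding theorem~\cite{Na}.

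\subsection{Structure of the paper}
Section~\ref{s:prelim} collects tools from computable and convex analysis. Section~\ref{s:cr} shows that martingales and convex functions define the same tests. Section~\ref{s:main} states and proves the two main theorems. Section~\ref{s:cons} gives the classical consequence, shows that the target dimension is optimal, and lists some open questions.

\section{Preliminaries on computable analysis and convexity}\label{s:prelim}

We write $|\cdot|$ for the Euclidean norm of a vector or of an array of partial derivatives, $\|\cdot\|$ for the operator norm, and $\lambda$ for Lebesgue measure. The set of points where $f$ is not differentiable is $\ND(f)$. A $C^1$ function is \emph{twice differentiable} at $z$ if its gradient is differentiable at $z$. The Hessian at $z$ is then symmetric. Let
\[
\Sym=\{S\in\R^{n\times n}: S=S^T,\ 0\le S\le I\},\qquad \Sym_1=\{S\in\Sym:\tr S\ge1\}.
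\]
These sets are compact and convex. Distances to them are measured in the operator norm.

\subsection{Computable functions and sets}
A \emph{$\Sigma^0_1$ set} in $\R^N$ is the union of a computable sequence of open rational balls, some of which may be empty. We may assume that their closures lie in the set. A \emph{$\Pi^0_2$ set} is an effective intersection of $\Sigma^0_1$ sets, and a \emph{$\Sigma^0_3$ set} is an effective union of $\Pi^0_2$ sets.

A function $f$ is \emph{computable on} a $\Sigma^0_1$ set $O$ if a Turing functional maps each Cauchy name of each $x\in O$ to a Cauchy name of $f(x)$. It is \emph{computably smooth on} $O$ if it is $C^\infty$ there and its partial derivatives of all orders are uniformly computable on $O$. We use the following standard facts (see \cite{We}). Maxima, minima and integrals of computable functions over closed rational boxes or balls are computable, also in the presence of parameters. Effective locally uniform limits of computable functions are computable. If $f$ is computable then $\{f>0\}$ is $\Sigma^0_1$. If $f$ is computable and $\nabla f$ is Lipschitz with a known constant, then $\nabla f$ is computable, since difference quotients converge at a known rate.

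When we say that one can \emph{compute} an object, we mean that an index for it is obtained effectively from indices for the given objects and from the stated bounds.

\subsection{Gauges}
A \emph{gauge} for a $\Sigma^0_1$ set $O\subseteq\R^N$ is a computably smooth function $\rho\colon\R^N\to[0,1]$ such that
\[
\{\rho>0\}=O,\qquad |\nabla\rho|\le\tfrac12,\qquad |D^2\rho|\le\tfrac12,\qquad (1+|x|)\rho(x)\le1 .
\]
Note that $\rho(x)\le|x-z|/2$ whenever $z\notin O$. So a function that vanishes outside $O$ and is bounded by a multiple of $\rho^2$ has derivative $0$ at each point outside $O$. Also, if $g$ is computable on $O$ and $|g|\le\rho$, then the extension of $g$ by $0$ is computable: given $x$ and $k$, wait until either $\rho(x)>0$ or $\rho(x)<2^{-k}$ is confirmed.

\begin{lemma}\label{lem:gauge}
Given a $\Sigma^0_1$ set $O$ and a positive computable function $h$ on $O$, one can compute a gauge $\rho$ for $O$ with $\rho\le h$ on $O$.
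\end{lemma}

\begin{proof}
Write $O=\bigcup_{j\ge 0}B_j$ with $\overline{B_j}\subseteq O$. Let $\beta_j\ge0$ be a standard smooth bump that is positive exactly on $B_j$. Compute a rational $c_j>0$ such that $c_j\beta_j\le2^{-j-1}\min\{h,(1+|x|)^{-1}\}$ on $\overline{B_j}$, and $|D^i(c_j\beta_j)|\le2^{-j-2}$ for $i\le j+2$. Let $\rho=\sum_jc_j\beta_j$.
\end{proof}

\subsection{Some notation and facts on convex functions}
A \emph{paraboloid of opening} $t\ge0$ is a function of the form $t|x|^2/2+(\text{affine})$. Let $u\colon\R^n\to\R$ be convex. Define $\Theta_u(z)$ to be the least $t$ such that some paraboloid of opening $t$ lies above $u$ and agrees with $u$ at $z$, and $\Theta_u(z)=\infty$ if there is none. Thus $\Theta_u(z)=\infty$ if $u$ is not differentiable at $z$, and otherwise
\[
\Theta_u(z)=\sup_{h\ne0}\ 2\,\frac{u(z+h)-u(z)-\nabla u(z)\cdot h}{|h|^2}.
\]
Hence $\Theta_{cu}=c\,\Theta_u$ for $c>0$, and for convex $u$ and $v$,
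\begin{equation}\label{eq:theta}
\Theta_u\le\Theta_{u+v}\le\Theta_u+\Theta_v .
\end{equation}
We say that $u$ has a \emph{second order expansion} at $z$ if $u(z+h)$ is a polynomial in $h$ of degree at most $2$, up to an error $o(|h|^2)$.

For Lipschitz $u$ and $t>0$, let $u^t$ be the pointwise infimum of all paraboloids of opening $t$ that lie above $u$. Let $\Omega_t(u)$ be the open set $\{u^t>u\}$.

\begin{lemma}\label{lem:env}
Let $u$ be convex and $L$-Lipschitz, and let $t>0$.
\begin{itemize}
\item[(a)] $u^t$ is convex and $L$-Lipschitz, and $\nabla u^t$ is $t$-Lipschitz. If $u$ is computable, then $u^t(x)$ and $\nabla u^t(x)$ are computable functions of $(x,t)$.
\item[(b)] $\Omega_t(u)=\{\Theta_u>t\}$. We have $D^2u^t/t\in\Sym$ almost everywhere, and $D^2u^t/t\in\Sym_1$ almost everywhere on $\Omega_t(u)$.
\item[(c)] $\Theta_{u^t}\le\min\{t,\Theta_u\}$.
\item[(d)] If $\Theta_u(z)<t$ and $u$ has a second order expansion at $z$, then $u^t$ is twice differentiable at $z$, and $D^2u^t(z)/t\in\Sym$.
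\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $c(a)=\max_h\,(u(a+h)-t|h|^2/2)$ and $P_a(x)=c(a)+t|x-a|^2/2$. Then $P_a$ is the lowest paraboloid above $u$ with opening $t$ and vertex at $a$. So
\[
u^t(x)=\min_aP_a(x)=\min_h\,(c(x+h)+t|h|^2/2).
\]
The function $c$ is convex and $L$-Lipschitz, and hence so is $u^t$. Both extrema are attained with $|h|\le2L/t$. The function $u^t-t|x|^2/2$ is an infimum of affine functions, so it is concave. Together with convexity of $u^t$, this shows that $\nabla u^t$ exists and is $t$-Lipschitz. Computability follows from the formulas.

(b) The first assertion holds because the minimum over $a$ is attained. By (a), $D^2u^t/t\in\Sym$ wherever the Hessian exists, which is almost everywhere. Let $x\in\Omega_t(u)$ be such a point. Choose $a$ with $P_a(x)=u^t(x)$, and $y$ with $P_a(y)=u(y)$. Then $y\ne x$, because $u(x)<P_a(x)$. The function $P_a-u^t$ is convex and nonnegative, and vanishes at $x$ and $y$. So it vanishes on the segment between them. Therefore $D^2u^t(x)$ has the eigenvalue $t$.

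(c) We have $\Theta_{u^t}\le t$ by (a). Suppose that $P\ge u$ is a paraboloid of opening at most $t$ with $P(z)=u(z)$. Since $P$ is the infimum of its tangent paraboloids of opening $t$, we have $u\le u^t\le P$.

(d) We may assume $z=0$ and $0\le u(x)\le\theta|x|^2/2$, where $\theta<t$. As $r\downarrow 0$, the functions $u_r(x)=r^{-2}u(rx)$ converge locally uniformly to a form $q(x)=Hx\cdot x/2$ with $0\le H\le\theta I$. They obey the same bounds as $u$. Fix $x$ and $\eps>0$. The paraboloid
\[
P(y)=q(x)+Hx\cdot(y-x)+t|y-x|^2/2+\eps
\]
lies above $q+\eps$ everywhere, and above $\theta|y|^2/2$ outside a bounded set. So $P\ge u_r$ for small $r$, and then $u_r(x)\le(u_r)^t(x)\le q(x)+\eps$. Thus $(u_r)^t(x)=r^{-2}u^t(rx)$ converges to $q(x)$ for each $x$. For differentiable convex functions with a differentiable limit, pointwise convergence implies locally uniform convergence of gradients \cite[Thm.~25.7]{Ro}. Hence $\nabla u^t(rx)/r\to Hx$ uniformly for $|x|\le1$.
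\end{proof}

\section{Computable randomness}\label{s:cr}

\subsection{Martingales on cubes}
A \emph{grid} $(R,b)$ consists of a half-open cube $R\subseteq\R^n$ with rational vertices and an integer $b\ge2$. The only \emph{cell} of level $0$ is $R$. Each cell of level $k$ is divided into $b^n$ congruent half-open cubes, its \emph{children}, which are the cells of level $k+1$. A \emph{martingale} on the grid is a function $M$ from cells to $[0,\infty)$ whose value at each cell is the mean of its values at the children. It is \emph{computable} if $M(Q)$ is a computable real uniformly in $Q$. It \emph{succeeds} on $z$ if it is unbounded on the cells containing $z$. The set of such $z$ is Lebesgue null.

\begin{deff}
A set $E\subseteq\R^n$ is \emph{computably null} if there are uniformly computable martingales on the grids $(m+[0,1)^n,2)$, $m\in\Z^n$, such that for each point of $E$ one of them succeeds on it. We regard them as a single martingale on the dyadic cubes of side at most $1$; an index for $E$ is an index for this martingale. A point $z$ is \emph{computably random} if $\{z\}$ is not computably null.
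\end{deff}

This agrees with the definition in \cite{BMN}, where one bets on the interleaved binary expansions of the coordinates. Indeed, a dyadic cube corresponds to a string whose length is a multiple of $n$, and a binary martingale grows by a factor of at most $2^n$ in $n$ steps.

\subsection{A correspondence between martingales and convex functions}
We use Brenier's theorem (\cite{Br}, \cite[Thm.~2.12]{Vi}) in this form: if $\mu$ is a compactly supported probability measure on $\R^n$, then there is a convex function on $(0,1)^n$ whose gradient maps Lebesgue measure on the cube to $\mu$. The proof below that this function is computable follows Galicki \cite{Ga2}, who treats absolutely continuous $\mu$.

\begin{prop}\label{prop:tests}
The following are equivalent for $E\subseteq\R^n$, uniformly in indices.
\begin{itemize}
\item[(i)] $E$ is computably null.
\item[(ii)] There is a computable sequence of grids, with uniformly computable martingales on them, whose success sets cover $E$.
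\item[(iii)] There is a computable convex $1$-Lipschitz function $u$ with $\Theta_u=\infty$ on~$E$.
\end{itemize}
\end{prop}

\begin{proof}
(i)$\to$(ii) is trivial.

(ii)$\to$(iii). It suffices to treat one martingale $M$ on one grid $(R,b)$. For, if we obtain functions $u_j$ in this way, then $\sum_{j\ge0}2^{-j-1}(u_j-u_j(0))$ is as required by \eqref{eq:theta}. After adding $1$ and rescaling we may assume $M(R)=1$. The martingale defines a probability measure on the infinite branches of the tree of cells. Let $\mu$ be its image on $\overline R$. Then
\begin{equation}\label{eq:mu}
\mu(\overline Q)\ge M(Q)\lambda(Q)/\lambda(R)\quad\text{for each cell }Q.
\end{equation}
We can compute the $\mu$-integral of a computable Lipschitz function by Riemann sums over the cells of one level.

Let $C=[0,1]^n$, and let $L$ be a rational bound for $|x|$ on $R$. Let $\mathcal X$ be the compact space of $L$-Lipschitz functions $\varphi\colon C\to\R$ with $\varphi(0)=0$, with the uniform norm. By Brenier's theorem there is a convex $\varphi_0\in\mathcal X$ such that $\nabla\varphi_0$ maps $\lambda|_C$ to $\mu$. For $\varphi\in\mathcal X$ put
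\[
\varphi^*(x)=\max_{y\in C}\,(x\cdot y-\varphi(y)),\qquad J(\varphi)=\int_C\varphi\,d\lambda+\int\varphi^*\,d\mu .
\]

\begin{claim}
The function $\varphi_0$ is computable.
\end{claim}

We have
\[
J(\varphi)=\int_C\big(\varphi(y)+\varphi^*(\nabla\varphi_0(y))\big)\,dy\ \ge\ \int_Cy\cdot\nabla\varphi_0(y)\,dy .
\]
Equality holds just if for almost every $y$ the function $y'\mapsto\nabla\varphi_0(y)\cdot y'-\varphi(y')$ is maximal at $y$. This is true for $\varphi_0$ by convexity, and it forces $\nabla\varphi=\nabla\varphi_0$ almost everywhere. So $\varphi_0$ is the unique minimizer of $J$.

The functional $J$ is $2$-Lipschitz. We can compute a finite $2^{-k}$-net $\mathcal X_k$ of $\mathcal X$ consisting of functions $\min_p(q_p+L|y-p|)$, normalized to vanish at $0$; here $p$ ranges over a fine finite lattice and the $q_p$ are rational. Evaluate $J$ on $\mathcal X_k$ to within $2^{-k}$. Let $\mathcal Y_k$ consist of the members whose computed value exceeds the least computed value by at most $4\cdot2^{-k}$. Then $\mathcal Y_k$ has a member within $2^{-k}$ of $\varphi_0$, and $J\le J(\varphi_0)+8\cdot2^{-k}$ on $\mathcal Y_k$. By compactness and uniqueness, $\diam\mathcal Y_k\to0$. Since these diameters are computable, we can approximate $\varphi_0$ to any given precision. This proves the claim.

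\smallskip
Now $u=\varphi_0^*$ is computable, convex and $\sqrt n$-Lipschitz. Almost every $y\in C$ is a subgradient of $u$ at $\nabla\varphi_0(y)$. Suppose $\theta=\Theta_u(z)<\infty$, and let $p=\nabla u(z)$. Subtracting the tangent plane at $z$ from $u$ leaves a nonnegative function that is at most $\theta(2r)^2/2$ on the closed ball $\overline B(z,2r)$. So each subgradient $y$ of $u$ at a point of $\overline B(z,r)$ satisfies $|y-p|\le2\theta r$. Therefore
\[
\mu(\overline B(z,r))\le\lambda(\overline B(p,2\theta r))\le(4\theta r)^n\qquad(r>0).
\]
By \eqref{eq:mu}, $M$ does not succeed on $z$. So $u/\sqrt n$ is as required.

(iii)$\to$(i). Let $w_k$ be the envelope of $2^{-k}u$ of opening $1$. For a dyadic cube $Q$ define
\[
M(Q)=\sum_{k\ge0}\frac1{\lambda(Q)}\int_Q\Delta w_k\,d\lambda .
\]
By the divergence theorem the $k$-th term is computable, and at most $2n2^{-k}/s$ if $Q$ has side $s$. So $M$ is a computable martingale. If $\Theta_u(z)=\infty$, then by Lemma~\ref{lem:env}(b) each term is at least $1$ for all sufficiently small $Q\ni z$. Thus $M$ succeeds on $z$.
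\end{proof}

It follows that computably null sets are closed under effective unions. Also, each of them is contained in a computably null $\Pi^0_2$ set, namely
\begin{equation}\label{eq:hull}
\{\Theta_u=\infty\}=\bigcap_{k\ge1}\Omega_k(u).
\end{equation}

\section{Computable randomness and differentiability}\label{s:main}

\begin{theorem}\label{thm:points}
The following are equivalent for $z\in\R^n$.
\begin{itemize}
\item[(i)] $z$ is computably random.
\item[(ii)] Every computable function $\R^n\to\R$ that is nondecreasing in each variable is differentiable at $z$.
\item[(iii)] Every computable Lipschitz function $\R^n\to\R$ is differentiable at $z$.
\item[(iv)] Every computable Lipschitz function $\R^n\to\R$ has all $n$ partial derivatives at $z$.
\item[(v)] Every computable convex function $\R^n\to\R$ with Lipschitz gradient is twice differentiable at $z$.
\end{itemize}
\end{theorem}

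\begin{theorem}\label{thm:sets}
The following are equivalent for $E\subseteq\R^n$.
\begin{itemize}
\item[(i)] $E$ is $\Sigma^0_3$ and computably null.
\item[(ii)] $E=\ND(f)$ for a computable Lipschitz map $f\colon\R^n\to\R^n$.
\item[(iii)] There are $n(n+1)/2+1$ computable convex functions with Lipschitz gradients such that $E$ is the set of points where at least one of them is not twice differentiable.
\item[(iv)] $E=\ND(f)$ for a computable map $f\colon\R^n\to\R^m$, for some $m$, whose components are nondecreasing in each variable.
\end{itemize}
In {\rm(ii)} one can arrange that at each point of $E$ some partial derivative of $f$ fails to exist.
\end{theorem}

We first build martingales from functions. This is then used in the harder construction of functions from martingales, which takes up Subsections~\ref{ss:blocks} to~\ref{ss:second}. The proofs are completed in Subsection~\ref{ss:proofs}.

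\subsection{From non-differentiability to martingales}
For Lipschitz functions, the next result is a uniform version of the theorem of Galicki and Turetsky \cite{GT}. As in \cite{BMN,Ni}, we use Doob's upcrossing strategy and grids shifted by~$1/3$.

\begin{prop}\label{prop:lebesgue}
Let $f\colon\R^n\to\R$ be computable and nondecreasing in each variable. Then $\ND(f)$ is computably null, uniformly in $f$. The same holds for computable Lipschitz maps $\R^n\to\R^m$, uniformly in the map and a Lipschitz constant.
\end{prop}

\begin{proof}
The second statement follows from the first by adding $L(x_1+\dots+x_n)$ to each component.

\subsubsection*{The martingales}
For a cube $Q=p+[0,s)^n$ and $i\le n$, let $m_i(p,s)$ be the mean of $f$ over the face $\{x\in\overline Q:x_i=p_i\}$, and put
\[
X_i(Q)=\big(m_i(p+se_i,s)-m_i(p,s)\big)/s .
\]
On every grid, $X=X_i$ is a computable martingale. We derive two kinds of martingales from it.

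Let $d(P)\ge0$ be $\sqrt{X(P)}$ minus the mean of $\sqrt X$ over the children of $P$. Then
\[
Y(Q)=\sqrt{X(Q)}+\sum_{P\supsetneq Q}d(P)
\]
is a computable martingale, where $P$ ranges over cells. The mean of $(\sqrt{X(P')}-\sqrt{X(P)})^2$ over the children $P'$ of $P$ equals $2\sqrt{X(P)}\,d(P)$. So if $Y$ does not succeed on $z$, then $X$ is bounded along $z$, and
\begin{equation}\label{eq:children}
\max_{P'}|X(P')-X(P)|\to0\quad\text{as the cells $P\ni z$ shrink.}
\end{equation}

Next, given rationals $0<\alpha<\beta$, let $\gamma=(\beta-\alpha)/3$. Compute rationals $\tilde X(Q)$ with $|\tilde X(Q)-X(Q)|<\gamma$. Call $Q$ \emph{active} if $\tilde X(Q)<\alpha$, or if its parent is active and $\tilde X(Q)\le\beta$. Let $Z_{\alpha,\beta}$ have value $\beta$ at the root. In passing from a cell to a child, let it change by the same amount as $X$ if the cell is active, and stay constant otherwise. Each completed run of active cells gains at least $\gamma$, and an unfinished run loses less than $\beta$. So $Z_{\alpha,\beta}$ is a computable martingale. If $X$ is bounded but does not converge along $z$, then some $Z_{\alpha,\beta}$ succeeds on $z$.

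We take all these martingales, for all $i$, on all grids $(R,2^j)$ with $j\ge 1$ and
\[
R=\tau+2^{-l}(m+[0,1)^n),\qquad \tau\in\{0,1/3\}^n,\ \ l\ge0,\ \ m\in\Z^n .
\]
By Proposition~\ref{prop:tests}, it suffices to show that $f$ is differentiable at each point $z$ on which none of them succeeds.

\subsubsection*{The verification}
Let $Q^\tau_k$ be the cube of the form $\tau+2^{-k}(m+[0,1)^n)$ that contains $z$. For each $\tau$ and $i$, the sequence $X_i(Q^\tau_k)$ converges to some $a^\tau_i\ge0$. Fix $j$ and apply \eqref{eq:children} to the grids $(Q^\tau_l,2^j)$ for $l<j$. We obtain $\eps_{k,j}$, tending to $0$ as $k\to\infty$, such that $|X_i(Q')-a^\tau_i|\le\eps_{k,j}$ for all $\tau,i$ and all $2^{jn}$ subcubes $Q'$ of $Q^\tau_k$ of side $s=2^{-k-j}$.

The lattices $2^{-k}\Z$ and $1/3+2^{-k}\Z$ are at distance $2^{-k}/3$. So for each $k$ there is $\tau=\tau_k$ such that $z$ is at distance at least $2^{-k}/6$ from the boundary of $Q^\tau_k$. Write $a=a^{\tau_k}$, $\one=(1,\dots,1)$ and $C_k=z+2^{-k}[-\frac18,\frac18]^n$. Assume $2^j>24(n+2)$. All points used below are within $(n+2)s$ of $C_k$ in each coordinate, and hence lie in $Q^\tau_k$.

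By monotonicity, $f(p)\le m_i(p,s)\le f(p+s\one)$. So if $p$ and $p+he_i$ are vertices of the subcubes, with $h$ of either sign, then
\[
f(p+he_i+s\one)-f(p)\ge m_i(p+he_i,s)-m_i(p,s)\ge a_ih-\eps_{k,j}2^{-k}.
\]
Given $x,y\in C_k$, choose vertices $p,q$ with $x\le p\le x+s\one$ and $y-(n+1)s\one\le q\le y-ns\one$, coordinatewise. Applying the last inequality once for each coordinate, with $h=q_i-p_i$, we get
\begin{align*}
f(y)-f(x)&\ge f(q+ns\one)-f(p)\\
&\ge a\cdot(y-x)-2^{-k}\big((n+2)2^{-j}\,a\cdot\one+n\eps_{k,j}\big).
\end{align*}
We may exchange $x$ and $y$, and $j$ is arbitrarily large. Hence
\[
\sup_{x,y\in C_k}|f(y)-f(x)-a^{\tau_k}\cdot(y-x)|=o(2^{-k}).
\]
As $C_{k+1}\subseteq C_k$, this implies $a^{\tau_{k+1}}-a^{\tau_k}\to0$. There are only finitely many vectors $a^\tau$, so $a^{\tau_k}$ is eventually constant. Its final value is the gradient of $f$ at $z$.
\end{proof}

\subsection{The building blocks}\label{ss:blocks}
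Our aim is Lemma~\ref{lem:local}. We begin by making the function $u$ of Proposition~\ref{prop:tests} regular at all points where $\Theta_u$ is finite.

\begin{lemma}\label{lem:clean}
Given a computably null set $E$, one can compute a convex $4$-Lipschitz function $u$ such that $\Theta_u=\infty$ on $E$, and $u$ has a second order expansion at every point where $\Theta_u<\infty$.
\end{lemma}

\begin{proof}
We compute convex functions $w_k$ with $2$-Lipschitz gradients by recursion on $k\ge0$. The set $E_k=E\cup\bigcup_{j<k}\ND(\nabla w_j)$ is computably null by Proposition~\ref{prop:lebesgue}. Compute a convex $4^{-k}$-Lipschitz function $v_k$ with $\Theta_{v_k}=\infty$ on $E_k$. Using the envelopes of $v_k$ of opening $4^{-i}$, let
\[
w_k=\sum_{i=0}^k2^i\,(v_k)^{4^{-i}}+c_k,
\]
where the constant $c_k$ makes $w_k(0)=0$. Then $w_k$ is $2^{1-k}$-Lipschitz and $\nabla w_k$ is $2$-Lipschitz. So $u=\sum_kw_k$ is computable, convex and $4$-Lipschitz.

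Fix $z$. Let $\ell_k=2^{-i}$ for the least $i\le k$ with $\Theta_{v_k}(z)>4^{-i}$, and $\ell_k=0$ if there is no such $i$. We show that
\begin{equation}\label{eq:A1}
\sum_k\ell_k\le n\,\Theta_u(z)\qquad\text{and}\qquad\Theta_{w_k}(z)\le6\ell_k+2^{1-k}.
\end{equation}
By Lemma~\ref{lem:env}(b), $\Delta w_k\ge\ell_k$ almost everywhere in a neighbourhood of $z$. So the mean of $w=w_0+\dots+w_m$ over a small sphere of radius $r$ about $z$ exceeds $w(z)$ by at least $(\ell_0+\dots+\ell_m)r^2/(2n)$. This excess is at most $\Theta_w(z)r^2/2\le\Theta_u(z)r^2/2$, which gives the first inequality. For the second, Lemma~\ref{lem:env}(c) and \eqref{eq:theta} yield
\[
\Theta_{w_k}(z)\le\sum_{j=0}^k2^j\min\{4^{-j},\Theta_{v_k}(z)\}.
\]
If $\ell_k=0$, the sum is at most $2^{k+1}4^{-k}$. If $\ell_k=2^{-i}$, the terms with $j\ge i$ contribute at most $2\ell_k$, and those with $j<i$ at most $2^i4^{1-i}=4\ell_k$.

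If $z$ lies in some $E_j$, then $\ell_k=1$ for all $k\ge j$, so $\Theta_u(z)=\infty$. Suppose now that $\Theta_u(z)<\infty$. Then $z$ lies in no $E_j$. So every $w_k$ is twice differentiable at $z$, and hence has a second order expansion there. By \eqref{eq:A1}, $\sum_k\Theta_{w_k}(z)<\infty$. Since
\[
0\le\frac{w_k(z+h)-w_k(z)-\nabla w_k(z)\cdot h}{|h|^2}\le\frac{\Theta_{w_k}(z)}2,
\]
dominated convergence allows us to sum these expansions.
\end{proof}

Next we smooth each envelope $u^t$ inside $\Omega_t(u)$ and average over $t$. The idea is that at a given point $x$, only the single value $t=\Theta_u(x)$ can cause a failure of differentiability.

\begin{lemma}\label{lem:global}
Given a computably null set $E$ and a rational $\eps\in(0,1]$, one can compute a $C^1$ function $w\colon\R^n\to\R$, its gradient, and a $\Sigma^0_1$ set $\Omega\supseteq E$ such that
\begin{itemize}
\item[(a)] $w(0)=0$ and $|\nabla w|\le\eps$;
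\item[(b)] $w$ is twice differentiable everywhere, and $\dist(D^2w,\Sym)\le\eps$;
\item[(c)] on $\Omega$, the function $w$ is computably smooth and $\dist(D^2w,\Sym_1)\le\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta=\eps/5$. Take $u$ from Lemma~\ref{lem:clean}, multiplied by $\delta/4$, and write $\Omega_t=\Omega_t(u)$. For $t\in[1,2]$, the map $g_t=\nabla u^t/t$ is $1$-Lipschitz and $|g_t|\le\delta$. Let $\rho$ be a gauge for the $\Sigma^0_1$ set $\{(x,t):t>0,\ x\in\Omega_t\}\subseteq\R^{n+1}$, and let $r=r(x,t)=\delta\rho(x,t)^2$. All derivatives below are with respect to $x$. We have $|\nabla r|\le\delta$ and $\|D^2r\|\le2\delta$.

Fix an even, nonnegative, computably smooth function $\eta$ with integral $1$ and support in the unit ball. Define
\[
w_t(x)=\frac1t\int u^t(x+r(x,t)y)\,\eta(y)\,dy,\qquad w(x)=\int_1^2(w_t(x)-w_t(0))\,dt .
\]
Then
\begin{equation}\label{eq:gradwt}
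\nabla w_t(x)=\int\Big(g_t(x+ry)+\big(y\cdot g_t(x+ry)\big)\nabla r\Big)\eta(y)\,dy .
\end{equation}
So $w$ and $\nabla w$ are computable, (a) holds, and the maps $\nabla w_t$ have a common Lipschitz constant. Since $\eta$ is even, \eqref{eq:gradwt} also gives $|\nabla w_t-g_t|\le2r$. Fix $x$.

\smallskip
\n\emph{Case 1: $t<\Theta_u(x)$.} Then $r>0$ and $B(x,r)\subseteq\Omega_t$. For almost every $y$, the map $g_t$ is differentiable at $x+ry$. Put $T=I+y(\nabla r)^T$. Differentiating \eqref{eq:gradwt} under the integral sign, we obtain
\[
D^2w_t(x)=\int\Big(T^T\,Dg_t(x+ry)\,T+\big(y\cdot g_t(x+ry)\big)D^2r\Big)\eta(y)\,dy .
\]
This is within $2\delta+3\delta^2\le\eps$ of $\int Dg_t(x+ry)\eta(y)\,dy$, which lies in $\Sym_1$ by Lemma~\ref{lem:env}(b).

\smallskip
\n\emph{Case 2: $t>\Theta_u(x)$.} Then $u$ has a second order expansion at $x$. By Lemma~\ref{lem:env}(d), $g_t$ is differentiable at $x$ and $Dg_t(x)\in\Sym$. Since $x\notin\Omega_t$, we have $r(x',t)\le|x'-x|^2$ for all $x'$. So $\nabla w_t$ has the same derivative at $x$ as~$g_t$.

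\smallskip
Thus for all but at most one $t\in[1,2]$, the Hessian $D^2w_t(x)$ exists and is within $\eps$ of $\Sym$. Dominated convergence and the convexity of $\Sym$ give (b).

Let $\Omega=\Omega_2$, which contains $E$. For $x\in\Omega$, Case~1 applies to all $t\in[1,2]$, so $\dist(D^2w(x),\Sym_1)\le\eps$. On $\Omega\times[1,2]$ we have $r>0$ and
\[
w_t(x)=t^{-1}r^{-n}\int u^t(y)\,\eta((y-x)/r)\,dy .
\]
This shows that $w$ is computably smooth on $\Omega$.
\end{proof}

\begin{lemma}\label{lem:local}
Given a computably null set $E$, a $\Sigma^0_1$ set $O\supseteq E$ with a gauge $\rho$, and a rational $\eps\in(0,1]$, one can compute a $C^1$ function $w\colon\R^n\to\R$, its gradient, and a $\Sigma^0_1$ set $O'$ with $E\subseteq O'\subseteq O$ such that
\begin{itemize}
\item[(a)] $|w|+|\nabla w|\le\eps\rho^3$;
\item[(b)] $w$ is twice differentiable everywhere, and $\dist(D^2w,\Sym)\le\eps$;
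\item[(c)] on $O'$, the function $w$ is computably smooth and $\dist(D^2w,\Sym_1)\le\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a computably smooth nondecreasing function $\chi$ that is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. Let $\phi_0=\chi(\rho)$, and $\phi_j=\chi(2^j\rho)-\chi(2^{j-1}\rho)$ for $j\ge1$. The $\phi_j$ form a locally finite partition of unity on $O$: on $\{\rho>2^{-m}\}$ we have $\phi_j=0$ for all $j>m$. On the support of $\phi_j$ we have $\rho\ge2^{-j-1}$, and hence $|x|\le2^{j+1}$.

Apply Lemma~\ref{lem:global} with $\eps_j\le\eps/2$ to obtain $w_j$ and a set $U_j\supseteq E$ in the role of $\Omega$. On the support of $\phi_j$ we have $|w_j|\le2^{j+1}\eps_j$ and $|\nabla w_j|\le\eps_j$. We can compute bounds for the first two derivatives of $\phi_j$. So we can effectively choose $\eps_j$ so small that everywhere
\[
|\phi_jw_j|+|\nabla(\phi_jw_j)|\le2^{-j-1}\eps\rho^3,\qquad\|D^2(\phi_jw_j)-\phi_jD^2w_j\|\le2^{-j-2}\eps .
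\]
Let $w=\sum_j\phi_jw_j$ and $O'=\bigcup_m\big(\{\rho>2^{-m}\}\cap U_0\cap\dots\cap U_m\big)$.

The series for $w$ and $\nabla w$ converge effectively and uniformly, and (a) holds. At points outside $O$, (a) implies that $D^2w$ exists and is $0$. On $O$ the sum is locally finite, and $D^2w$ is within $\eps/2$ of the convex combination $\sum_j\phi_jD^2w_j$. This gives (b) and (c).
\end{proof}

\subsection{Passing to the limit}\label{ss:limit}
For a Lipschitz map $f\colon\R^n\to\R^N$ let
\[
\osc f(z)=\max_{i\le n}\ \limsup_{s,t\downarrow0}\left|\frac{f(z+se_i)-f(z)}s-\frac{f(z+te_i)-f(z)}t\right| .
\]
This is a seminorm in $f$. It is at most twice the Lipschitz constant of $f$, and it vanishes if all partial derivatives of $f$ exist at $z$. Both of our constructions will fit the following pattern.

\begin{lemma}\label{lem:limit}
Let $f_k\colon\R^n\to\R^N$ be uniformly computable and everywhere differentiable, with $\|Df_k\|\le C$. Let $\rho_k$ be a gauge for a set $O_k$ on which $f_k$ is smooth. Suppose that for all $k\ge0$,
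\begin{equation}\label{eq:scheme}
\begin{gathered}
\rho_{k+1}\le\rho_k,\qquad |f_{k+1}-f_k|\le2^{-k-1}\rho_k^2,\\
\rho_k\,(1+|D^2f_k|)\le2^{-k}\ \text{ on }O_k .
\end{gathered}
\end{equation}
Then $f=\lim_kf_k$ is computable and $C$-Lipschitz, and is differentiable outside $G=\bigcap_kO_k$. For $z\in G$,
\[
\osc f(z)\ge n^{-1/2}\limsup_{k,l\to\infty}\|Df_k(z)-Df_l(z)\| .
\]
\end{lemma}

\begin{proof}
We have $|f-f_k|\le2^{-k}\rho_k^2$. So $f$ is computable and $C$-Lipschitz, and if $z\notin O_k$ then $f$ has the same derivative at $z$ as $f_k$.

Let $z\in G$ and $r_k=\rho_k(z)\in(0,2^{-k}]$. On $\overline B(z,r_k)$ we have $r_k/2\le\rho_k\le3r_k/2$. So this ball lies in $O_k$, and on it $|D^2f_k|\le2^{1-k}/r_k$ and $|f-f_k|\le\frac32\,2^{-k}r_k$. By Taylor's formula,
\[
\left|\frac{f(z+r_ke_i)-f(z)}{r_k}-Df_k(z)e_i\right|\le4\cdot2^{-k}.
\]
Finally, $\|A\|\le\sqrt n\max_i|Ae_i|$ for every matrix $A$ with $n$ columns.
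\end{proof}

\subsection{The construction of a Lipschitz map}\label{ss:first}

\subsubsection*{The algebraic part}
Suppose the current derivative is $A$. We need a coefficient matrix $\Psi$ such that $A-\Psi S$ stays in the unit ball for every $S\in\Sym$, and such that $\Psi S$ is not small for $S\in\Sym_1$. For $n\times n$ matrices $A,B$ define
\[
\Phi_B(A)=A+(I-AA^T)B .
\]
Fix a finite set $\mathcal B$ of rational matrices of norm at most $1$ such that every orthogonal matrix is within $1/4$ of a member of $\mathcal B$.

\begin{lemma}\label{lem:matrix}
Let $A,A',B$ have norm at most $1$.
\begin{itemize}
\item[(a)] $\|\Phi_B(A)\|\le2$ and $\|\Phi_B(A)-\Phi_B(A')\|\le3\|A-A'\|$.
\item[(b)] $\|A-\frac14\Phi_B(A)S\|\le1$ for all $S\in\Sym$.
\item[(c)] For each $A$ there is $B\in\mathcal B$ such that $|\Phi_B(A)x|\ge\frac34|x|$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) follows from $0\le I-AA^T\le I$ and $\|AA^T-A'A'^T\|\le2\|A-A'\|$.

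(b) Write $\Phi=\Phi_B(A)$. We have $\Phi^TA=I+(B^TA-I)(I-A^TA)$. So for a unit vector $x$ we have $\Phi^TAx=x+e$, where
\[
|e|^2\le4|(I-A^TA)x|^2\le4(1-|Ax|^2).
\]
Using $x\cdot Sx\ge|Sx|^2$ and $\|\Phi\|\le2$, we get
\begin{align*}
|Ax-\tfrac14\Phi Sx|^2&=|Ax|^2-\tfrac12(x+e)\cdot Sx+\tfrac1{16}|\Phi Sx|^2\\
&\le|Ax|^2-\tfrac12|Sx|^2+\tfrac14\big(|e|^2+|Sx|^2\big)+\tfrac14|Sx|^2\le1 .
\end{align*}

(c) Write $A=UP$ with $U$ orthogonal and $P\in\Sym$. Then $\Phi_U(A)=U(I+P-P^2)$, so $|\Phi_U(A)x|\ge|x|$. Choose $B\in\mathcal B$ with $\|B-U\|\le1/4$.
\end{proof}

\begin{prop}\label{prop:first}
Given a computably null $\Pi^0_2$ set $G$, one can compute a $2$-Lipschitz map $f\colon\R^n\to\R^n$ with $|f|\le1$ that is differentiable outside $G$ and satisfies $\osc f\ge1/(6n^2)$ on $G$.
\end{prop}

\begin{proof}
Write $G=\bigcap_kG_k$ with $G_k$ uniformly $\Sigma^0_1$. Let $B_0,B_1,\dots$ run cyclically through $\mathcal B$. Put $L_k=2-2^{-k}$ and $\eps_k=2^{-k-2}$.

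At stage $k$ we have a computable, everywhere differentiable map $f_k$ with $\|Df_k\|\le L_k$. We also have a $\Sigma^0_1$ set $O_k$, with $G\subseteq O_k\subseteq G_k$, on which $f_k$ is computably smooth. We start with $f_0=0$ and $O_0=G_0$. On $O_k$ define the computably smooth matrix function
\[
\Psi_k=\frac{L_k}4\,\Phi_{B_k}(Df_k/L_k),\qquad\text{so that}\quad\|\Psi_k\|\le1 .
\]
By Lemma~\ref{lem:gauge}, compute a gauge $\rho_k$ for $O_k$ such that $\rho_k\le\rho_{k-1}$ if $k>0$, and
\[
\rho_k\,(1+|D^2f_k|+|D\Psi_k|)\le2^{-k}\quad\text{on }O_k .
\]
Apply Lemma~\ref{lem:local} to $G,O_k,\rho_k,\eps_k$ to obtain $w_k$ and $O'_k$. Let $O_{k+1}=O'_k\cap G_{k+1}$ and
\[
f_{k+1}=f_k-\Psi_k\nabla w_k\ \text{ on }O_k,\qquad f_{k+1}=f_k\ \text{ elsewhere.}
\]

Since $|f_{k+1}-f_k|\le\eps_k\rho_k^3$, the map $f_{k+1}$ is computable, and $Df_{k+1}=Df_k$ outside $O_k$. It is computably smooth on $O_{k+1}$. At a point of $O_k$ the product rule gives
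\begin{equation}\label{eq:step1}
Df_{k+1}=Df_k-\Psi_kS+R,\qquad S\in\Sym,\quad\|R\|\le2\eps_k .
\end{equation}
Here $R$ accounts for $\Psi_k(D^2w_k-S)$ and for the term containing $D\Psi_k$. On $O_{k+1}$ we can take $S\in\Sym_1$. By Lemma~\ref{lem:matrix}(b), $\|Df_{k+1}\|\le L_k+2\eps_k=L_{k+1}$. So the recursion continues and \eqref{eq:scheme} holds. Let $f=\lim_kf_k$. By Lemma~\ref{lem:limit}, it remains to prove the following.

\begin{claim}
Let $z\in G$, $A_k=Df_k(z)$, and $\omega=\limsup_{k,l\to\infty}\|A_k-A_l\|$. Then $\omega\ge1/(6n)$.
\end{claim}

We may assume $\omega\le1/6$. Let $A$ be a limit point of the sequence $A_k/L_k$. Since $L_k\to2$, we have $\limsup_k\|A_k/L_k-A\|\le1/12$. Choose $B\in\mathcal B$ for $A$ by Lemma~\ref{lem:matrix}(c), and consider the infinitely many $k$ with $B_k=B$. By Lemma~\ref{lem:matrix}(a), the least singular value of $\Phi_B(A_k/L_k)$ is at least $\frac34-\frac3{12}-o(1)$. So that of $\Psi_k(z)$ is at least $\frac14-o(1)$. Every $S\in\Sym_1$ has norm at least $1/n$. By \eqref{eq:step1}, $\|A_{k+1}-A_k\|\ge\frac1{4n}-o(1)$ for these $k$. Hence $\omega\ge1/(4n)$.
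\end{proof}

\subsection{The construction for second derivatives}\label{ss:second}
The perturbations $\Psi_k\nabla w_k$ are not gradients, so we need a different way to keep the derivative bounded. We take steps of length about $1/k$ in a normal direction. The squares of these lengths are summable, while the lengths are not.

\begin{prop}\label{prop:second}
Let $d=n(n+1)/2$. There are rationals $c,C>0$, depending only on $n$, with the following property. Given a computably null $\Pi^0_2$ set $G$, one can compute a $C^1$ map $F\colon\R^n\to\R^{d+1}$ with $|F(0)|,|DF(0)|\le1$ such that $DF$ is $C$-Lipschitz, is differentiable outside $G$, and satisfies $\osc DF\ge c$ on $G$.
\end{prop}

\begin{proof}
Identify the symmetric $n\times n$ matrices with $\R^d$ by a computable linear isometry for the Euclidean norm. For a twice differentiable map $F_k\colon\R^n\to\R^{d+1}$, let $H_k(x)$ be the $(d+1)\times d$ matrix whose rows are the Hessians of the components of $F_k$ at $x$. For a $(d+1)\times d$ matrix $H$ of rank $d$, let $\nu(H)$ be the normalized vector of signed maximal minors. This is a unit vector orthogonal to the range of $H$, and it is a computably smooth function of $H$.

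Write $G=\bigcap_kG_k$ as before. At stage $k$ we have a map $F_k$ that is twice differentiable everywhere, such that $F_k$ and $DF_k$ are computable. It is computably smooth on a $\Sigma^0_1$ set $O_k$ with $G\subseteq O_k\subseteq G_k$. For all $x$ and all unit vectors $\xi\in\R^d$ we maintain
\begin{equation}\label{eq:inv}
1-\sum_{j<k}2^{-j-2}\le|H_k(x)\xi|\le1+\sum_{j<k}\Big(2^{-j-2}+\frac n{(j+1)^2}\Big).
\end{equation}
In particular, all singular values of $H_k$ lie in $[\frac12,2n+2]$. We start with $O_0=G_0$ and the homogeneous quadratic map $F_0$ for which $H_0\xi=(\xi,0)$.

On $O_k$ let $\alpha_k=\nu(H_k)/(k+1)$. Compute a gauge $\rho_k$ for $O_k$ such that $\rho_k\le\rho_{k-1}$ if $k>0$, and
\[
\rho_k\,(1+|D^3F_k|+|D\alpha_k|+|D^2\alpha_k|)\le2^{-k}\quad\text{on }O_k .
\]
Apply Lemma~\ref{lem:local} with $\eps_k=2^{-k-2}/(3n)$ to obtain $w_k$ and $O'_k$. Let $O_{k+1}=O'_k\cap G_{k+1}$ and
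\[
F_{k+1}=F_k+\alpha_kw_k\ \text{ on }O_k,\qquad F_{k+1}=F_k\ \text{ elsewhere.}
\]

We have $|\alpha_kw_k|\le\eps_k\rho_k^3$ and $|D(\alpha_kw_k)|\le2\eps_k\rho_k^2$. So $F_{k+1}$ and $DF_{k+1}$ are computable, and outside $O_k$ the first and second derivatives of $F_{k+1}$ exist and agree with those of $F_k$. At a point of $O_k$ the product rule gives
\begin{equation}\label{eq:step2}
H_{k+1}=H_k+\alpha_kS^T+R,\qquad|R|\le(\sqrt n+2)\eps_k\le2^{-k-2}.
\end{equation}
Here $S\in\Sym$ is viewed as a vector in $\R^d$, so that $|S|\le\sqrt n$. On $O_{k+1}$ we can take $S\in\Sym_1$. Since $\alpha_k$ is orthogonal to the range of $H_k$,
\[
|H_k\xi|^2\le|(H_k+\alpha_kS^T)\xi|^2\le|H_k\xi|^2+\frac n{(k+1)^2}.
\]
As $|H_k\xi|\ge1/2$, this and \eqref{eq:step2} give \eqref{eq:inv} for $k+1$.

The maps $f_k=DF_k$ satisfy the hypotheses of Lemma~\ref{lem:limit} with $C=(2n+2)d$. The $F_k$ converge effectively and uniformly to a $C^1$ map $F$ with $DF=\lim_kf_k$. Also $|F-F_0|\le1$ and $|DF-DF_0|\le1$.

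By compactness there is a rational $c_0>0$ such that $\nu(H)\cdot\nu(H')\ge1/2$ whenever $H,H'$ have all their singular values in $[\frac12,2n+2]$ and $\|H-H'\|\le c_0$. Let $z\in G$, and suppose that $\limsup_{k,l}\|H_k(z)-H_l(z)\|<c_0$. Then for some $l$, the vector $\nu=\nu(H_l(z))$ satisfies $\nu\cdot\alpha_k(z)\ge\frac1{2(k+1)}$ for all $k\ge l$. Let $\iota\in\R^d$ represent the identity matrix, so that $S\cdot\iota=\tr S$. By \eqref{eq:step2},
\[
\nu\cdot H_{k+1}(z)\iota-\nu\cdot H_k(z)\iota\ge\frac1{2(k+1)}-\sqrt n\,2^{-k-2}\qquad(k\ge l).
\]
So $H_k(z)$ is unbounded, contrary to \eqref{eq:inv}. Since $\|Df_k-Df_l\|\ge n^{-1/2}\|H_k-H_l\|$, Lemma~\ref{lem:limit} now gives $\osc DF(z)\ge c_0/n$.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
(i)$\to$(ii) follows from Proposition~\ref{prop:lebesgue}, and (ii)$\to$(iii) by adding a linear function. (iii)$\to$(iv) is trivial. For (iii)$\to$(v), apply (iii) to the components of the gradient.

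Suppose $z$ is not computably random. By \eqref{eq:hull}, it lies in a computably null $\Pi^0_2$ set $G$. Some component of the map in Proposition~\ref{prop:first} refutes (iv). Some component of the map in Proposition~\ref{prop:second}, with $C|x|^2/2$ added to make it convex, refutes (v).
\end{proof}

Since $\osc$ uses only increments in the positive coordinate directions, these counterexamples can be restricted to $[0,1]^n$ when $z\in[0,1)^n$. So the theorem also answers the question in the form asked in \cite{BMN}.

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
(i)$\to$(ii). Write $E=\bigcup_mE_m$ with $E_m$ uniformly $\Pi^0_2$. The martingale for $E$ shows that the $E_m$ are uniformly computably null. Let $g_m$ be the map given by Proposition~\ref{prop:first} for $E_m$, and let $C=2$, $c=1/(6n^2)$. Choose a rational $\kappa\in(0,1)$ with $2C\kappa/(1-\kappa)<c$. Then $f=\sum_m\kappa^mg_m$ is computable and Lipschitz.

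If $z\notin E$, then each $g_m$ is differentiable at $z$. The Lipschitz constants of the tails of the series tend to $0$, so $f$ is differentiable at $z$. If $z\in E$, let $m$ be least such that $z\in E_m$. The earlier terms are differentiable at $z$, so
\[
\osc f(z)\ge\kappa^m\Big(c-\frac{2C\kappa}{1-\kappa}\Big)>0 .
\]
Thus some partial derivative of $f$ does not exist at $z$.

(i)$\to$(iii). Form the same sum with the maps and constants of Proposition~\ref{prop:second}. The argument just given, applied to the derivatives, yields a computable $F\colon\R^n\to\R^{d+1}$ such that $DF$ is Lipschitz and $\ND(DF)=E$. Add a large multiple of $|x|^2$ to each component.

(ii)$\to$(iv) and (iii)$\to$(iv). Add a suitable linear function to each component of the map, or of the gradients.

(iv)$\to$(i). The set $E$ is computably null by Proposition~\ref{prop:lebesgue}. That it is $\Sigma^0_3$ is shown in \cite{GT}; we recall the reason. Let $A_k(z)$ be the matrix with columns $2^k(f(z+2^{-k}e_i)-f(z))$. Then $f$ is differentiable at $z$ if and only if
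\[
\forall j\,\exists k\,\forall h\in\Q^n\ \big[\,|h|<2^{-k}\ \Rightarrow\ |f(z+h)-f(z)-A_k(z)h|\le2^{-j}|h|\,\big].
\]
(If this holds, the matrices $A_k(z)$ chosen for $j=0,1,\dots$ form a Cauchy sequence, and their limit is the derivative.) For fixed $j$ and $k$, the set of $z$ where the condition fails is $\Sigma^0_1$, uniformly.
\end{proof}

\section{Consequences of Theorem~\ref{thm:sets}}\label{s:cons}

\subsection{Zahorski's theorem in $\R^n$}

\begin{cor}\label{cor:zahorski}
Let $m\ge n$. A set $E\subseteq\R^n$ is the non-differentiability set of a Lipschitz map $\R^n\to\R^m$ if and only if it is a Lebesgue null $G_{\delta\sigma}$ set. These are also exactly the sets of points where at least one of $n(n+1)/2+1$ convex functions with Lipschitz gradients fails to be twice differentiable.
\end{cor}

\begin{proof}
All our proofs relativize to an oracle. Each Lipschitz map is computable in some oracle, and each $G_{\delta\sigma}$ set is $\Sigma^0_3$ in some oracle. If $E$ is null, choose open sets $U_j\supseteq E$ with $\lambda(U_j)\le2^{-j}$. The martingale $M(Q)=\sum_j\lambda(U_j\cap Q)/\lambda(Q)$ succeeds on each point of $E$, and is computable in some oracle. Conversely, success sets are null. Now apply Theorem~\ref{thm:sets} relative to the join of the relevant oracles. For $m>n$, append zero components.
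\end{proof}

\subsection{The dimension of the target}
Preiss and Speight \cite[Thm.~1.1 and Section~5]{PS} prove the following for $n\ge2$. Let $\tilde N\subseteq\R$ be a Lebesgue null set that has full measure for some doubling measure on $\R$. Let $N\subseteq\R^n$ be any null $G_\delta$ set that contains $T(\R^{n-1}\times\tilde N)$ for all affine maps $T$ with rational coefficients. Then each Lipschitz map $\R^n\to\R^{n-1}$ is differentiable at some point of $N$. So Corollary~\ref{cor:zahorski} fails for $m<n$. We check that the same holds for Theorem~\ref{thm:sets}.

\begin{prop}\label{prop:target}
For $n\ge2$ there is a computably null $\Pi^0_2$ set in $\R^n$ that contains a point of differentiability of every Lipschitz map $\R^n\to\R^{n-1}$.
\end{prop}

\begin{proof}
Let $\mu$ give mass $1$ to each interval $[m,m+1)$, $m\in\Z$, and divide the mass of each triadic interval among its thirds in the ratio $1:2:1$. Adjacent triadic intervals of equal length have masses within a factor of $2$, so $\mu$ is doubling. At each step the martingale $\mu(I)/\lambda(I)$ is multiplied by $3/4$ or $3/2$, independently and with $\mu$-probability $1/2$ each. By the strong law of large numbers, its success set $\tilde N$ has full $\mu$-measure.

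View this as a martingale on triadic cubes that depends only on the last coordinate. Proposition~\ref{prop:tests} gives a computable convex Lipschitz function $u$ with $\Theta_u=\infty$ on $\R^{n-1}\times\tilde N$. If $T$ is invertible, then $u\circ T^{-1}$ shows that $T(\R^{n-1}\times\tilde N)$ is computably null. Otherwise the range of $T$ lies in a hyperplane $\{\ell=0\}$ for a nonconstant rational affine function $\ell$, and we use $|\ell|$. The union of all these sets is computably null. By \eqref{eq:hull}, it is contained in a computably null $\Pi^0_2$ set $N$.
\end{proof}

There is no conflict with Theorem~\ref{thm:points}(iii). There, different non-random points may use different components of the map.

\subsection{Future directions} \

\n\emph{Fewer convex functions.} We do not know whether the number $n(n+1)/2+1$ in Theorem~\ref{thm:sets} is optimal for $n\ge2$, or even whether one function suffices.

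\smallskip
\n\emph{Higher derivatives.} Let $k\ge2$ and $n\ge2$. If every computable $C^k$ function with Lipschitz $k$-th derivatives is $k+1$ times differentiable at $z\in\R^n$, must $z$ be computably random? The cases $k=0,1$ are in Theorem~\ref{thm:points}. The normal perturbations of Subsection~\ref{ss:second} make sense for every $k$, but our building blocks rely on convexity.

\end{document}
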